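\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\Orb}{\mathsf O}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\tors}{\mathrm{tors}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{cited}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{center}{\bf Torsion in Variations of Hodge Structure}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
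\end{center}

\section{Introduction}

This paper establishes the geometric torsion conjecture for an arbitrary polarizable variation of integral Hodge structure
$$
\V\to S
$$
over a quasi-projective base, and applies it to congruences between abelian varieties. The problem comes from the following example. If $A\to C$ is an abelian scheme without fixed part over a complex curve, and $\V$ is its first homology, then the torsion sections of $A$ form the group
$$
H^1(C,\V)_{\tors}.
$$
The classical conjecture \cite{CT1,BT2} bounds the order of this group in terms of the relative dimension of $A$ and the gonality of $C$. The group makes sense in any weight. For odd-degree cohomology without invariants it consists of the torsion normal functions. For $\V=Hom(\V_1,\V_2)$ it measures the homomorphisms modulo $N$ which do not lift, and its boundedness is the geometric form of the Frey--Mazur problem.

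For elliptic curves the conjecture follows from the growth of the gonality of modular curves \cite{Ab}. Bakker and Tsimerman proved it for abelian varieties with real multiplication \cite{BT2}, and solved the Frey--Mazur problem for elliptic curves \cite{BT1}. The case of all abelian varieties is a recent theorem of Looper and Yap \cite{LY}. For the pullbacks of a general variation $\V\to S$, the available results concern either a one-dimensional base $S$ (Cadoret--Tamagawa \cite{CT2}, Ellenberg--Hall--Kowalski \cite{EHK}) or full level structures (Brunebarbe \cite{Br}, following Nadel \cite{Na} and Hwang--To \cite{HT}). To our knowledge, the case of a single torsion class over a base of higher dimension has remained open.

We proceed as follows. In \S2 we collect background material, including the Arakelov inequality. It bounds the degree of a rational curve in $S$ by the number of its punctures with non-trivial monodromy, which we call cusps.

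In \S3 we show that, in an infinite tower of congruence covers, high vanishing along a divisor of bounded degree can be imposed at arbitrarily small cost in positivity. Counting sections on covers in this way goes back to the weak Lefschetz theorems of Nori \cite{No} and Napier--Ramachandran \cite{NR}.

In \S4 we prove that a generic sequence of curves which carry torsion of growing order has few cusps compared to its degree. Playing such an estimate against negative curvature is the strategy of \cite{Na,BT2,Br}. For powers of one prime the estimate follows from an $\ell$-adic limit argument like that of \cite{CT2}. Large primes are the main difficulty, because the curves then lift to no fixed cover of $S$. We pass to their limit current on all birational models, as McQuillan does for entire curves \cite{McQ}. We then record, in the spirit of the local limits of \cite{ABB}, the smallest rational subspace whose reduction contains the torsion point. This cuts the current into closed pieces which do lift to $\ell$-adic covers.

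In \S5 we combine these results to obtain the main theorem: for each $d$ there is a constant $b(S,\V,d)$ such that
$$
\left|H^1(C,c^*\V)_{\tors}\right|\leq b(S,\V,d)
$$
for every morphism $c:C\to S$ from a smooth curve of gonality at most $d$. There is no restriction on the weight of $\V$, the dimension of $S$, the degree of $c$ or the number of punctures of $C$. The constant is not effective. As a corollary we obtain a geometric Frey--Mazur theorem for abelian varieties of every dimension.

\section{Preliminaries}

Let $S$ be a smooth, connected, quasi-projective complex variety. Let $\V$ be a local system of free $\Z$-modules of rank $r$ on $S$, with fiber $V_\Z$ and monodromy group $\Gamma$. A \emph{subspace} always means a subspace of $V=V_\Z\otimes\Q$, and we write $W(N)$ for the image of $W\cap V_\Z$ in $V_\Z/N$.

Given a group $\Pi$ acting on $V_\Z$, a subspace is \emph{$\Pi$-finite} if its orbit is finite. Such subspaces are closed under intersection. Hence, for any field $K\supset\Q$, each subset of $V_K$ lies in $W_K$ for a smallest $\Pi$-finite $W$, which we call its \emph{$\Pi$-hull}.

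\begin{lemma}\label{haar}
Let $\bar\Pi$ be the closure of the image of $\Pi$ in $GL(V_\Z\otimes\Z_\ell)$, and let $\Xi\subset V_{\Q_\ell}$ have $\Pi$-hull $W$. For Haar almost every $g\in\bar\Pi$, each subspace $H$ with $g\Xi\subset H_{\Q_\ell}$ contains $gW$.
\end{lemma}

\begin{proof}
Note that $\bar\Pi$ permutes each finite $\Pi$-orbit of subspaces. Let $R(g)$ be the smallest subspace with $g\Xi\subset R(g)_{\Q_\ell}$. The distribution of $R(g)$ is a $\Pi$-invariant probability measure on a countable set, so $R(g)$ is almost surely $\Pi$-finite. In that case $g^{-1}R(g)\supset W$.
\end{proof}

A \emph{curve in $S$} is a morphism $c:C\to S$ from a smooth, connected, quasi-projective curve. We denote its smooth completion by $\bar C$, and its monodromy group by $\Gamma_C\subset\Gamma$. The long exact sequence of $0\to V_\Z\to V\to V/V_\Z\to0$ gives
\begin{equation}\label{tors}
H^1(C,\V)_{\tors}=\operatorname{coker}\bigl(V^{\Gamma_C}\to(V/V_\Z)^{\Gamma_C}\bigr).
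\end{equation}
This finite group is generated by $r$ elements. It depends only on the conjugacy class of $\Gamma_C$, and so does not change when points are removed from $C$. A \emph{cusp} is a point of $\bar C-C$ with non-trivial local monodromy, and $s(C)$ is the number of cusps.

By a \emph{variation} we mean a finite direct sum of polarizable variations of pure integral Hodge structure. We shall use the following results.

\begin{cited}[Deligne \cite{De}, Schmid \cite{Sch}]
The rational local system underlying a variation on $S$ is semisimple, and its global flat sections form a constant subvariation.
\end{cited}

In particular, a variation with finite monodromy has flat Hodge filtration. Applying the theorem to $End(\V)$, whose central flat idempotents must have type $(0,0)$, we also see that the isotypic components of $\V_\Q$ are subvariations.

\begin{cited}[Bakker--Brunebarbe--Tsimerman \cite{BBT}]
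The period map of a variation is the composite of a dominant algebraic morphism and a closed immersion.
\end{cited}

\begin{lemma}[Arakelov inequality]\label{arakelov}
Let $\V$ be a variation with generically immersive period map, and $L$ an ample divisor on a compactification of $S$. There are a constant $b$ and a proper closed subset $Z\subset S$ such that
$$
\bar C\cdot L\leq b\,s(C)
$$
whenever $\bar C=\PP^1$ and $c(C)\not\subset Z$.
\end{lemma}

\begin{proof}
We recall the standard argument (cf.\ \cite{Br}). Let $\Omega$ be the Chern form of $\bigotimes_p\det F^p$. It is semipositive, and positive where the period map is immersive. The variation $c^*\V$ extends to the complement of the cusps, so the Schwarz lemma for period maps \cite{Sch} gives $\int_C\Omega\leq b_1s(C)$.

Choose a finite \'etale cover $S'\to S$ with unipotent local monodromy along a normal crossing compactification which maps to the given one. The canonical extension $\lambda$ of $\bigotimes\det F^p$ is nef and big, and its degree on a curve meeting $S'$ is the integral of $\Omega$ \cite[\S5]{CKS}. Thus $t\lambda-L$ is effective for some $t$. Intersect this divisor with the preimage of $C$.
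\end{proof}

We next fix our notation for compactifications. Let $k\subset\C$ be a countable algebraically closed field over which $S$ is defined. A \emph{model} is a smooth projective variety $Y$ with a simple normal crossing divisor $E=\sum E_j$, both defined over $k$, such that $Y-E$ is a dense open subset of $S$. A model $Y'$ is \emph{higher} than $Y$ if $Y'-E'\subset Y-E$ and this inclusion extends to a morphism $Y'\to Y$. The models form a countable directed system.

A \emph{stratum} is $Y$ itself or a connected component of an intersection of some of the $E_j$. Any irreducible $k$-subvariety of $Y$ becomes a stratum on a higher model which is isomorphic to $Y$ over its generic point.

The local system $\V$ extends to the real oriented blow-up $\hat Y$ of $Y$ along $E$. For a stratum or a point $G$, let $\Pi_G$ be the fundamental group of the preimage of $G$ in $\hat Y$. Thus $\Pi_y=\Z^I$, where $I$ indexes the components of $E$ through $y$. We write $\Pi_j$ for $\Pi_{E_j}$, and $\gamma_j$ for the monodromy of its central loop around $E_j$.

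Choose a neighborhood $U_j$ of $E_j$ whose preimage in $\hat Y$ deformation retracts onto that of $E_j$. Choose also a Green function $g_j$ with compact support in $U_j$, so that
$$
dd^cg_j=[E_j]-\tau_j
$$
for a smooth form $\tau_j$.

A finite set $\Sigma$ with an action of $\pi_1(Y-E)$ determines a normal finite cover $\pi:Y_\Sigma\to Y$, defined over $k$. Locally it is the quotient of a Kummer cover by a diagonal group. This has the following consequences.
\begin{itemize}
\item The points over $y$ correspond to the $\Pi_y$-orbits in $\Sigma$.
\item The irreducible components over a stratum $G$ are normal and disjoint, and correspond to the $\Pi_G$-orbits.
\item We have $\pi^*E_j=\sum_\beta E_\beta$, where $\beta$ runs over the $\Pi_j$-orbits. Here $E_\beta$ is a Cartier divisor with irreducible support, of degree $|\beta|$ over $E_j$.
\end{itemize}

\begin{lemma}\label{big}
Given $Y$, $j$, an ample divisor $L$ and an integer $M>0$, there is $\eta>0$ with the following property. If $\Sigma$ is transitive and $\Sigma'\subset\Sigma$ is $\Pi_j$-stable with $|\Sigma'|\leq\eta|\Sigma|$, then a multiple of $\pi^*L-M\sum_{\beta\subset\Sigma'}E_\beta$ has a non-zero section.
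\end{lemma}

\begin{proof}
Put $A=\sum_{\beta\subset\Sigma'}E_\beta$ and $n=\dim Y$. Then $\OO_A(A)$ is the pullback of $\OO(E_j)$. The sheaf $\pi_*\OO_A$ is torsion free of rank $|\Sigma'|$ on $E_j$, and hence embeds in $\OO_{E_j}(t_0L)^{|\Sigma'|}$ for some $t_0$. For large $t$, vanishing along $tMA$ therefore imposes at most
$$
|\Sigma'|\sum_{0\leq i<tM}h^0\bigl(E_j,(t+t_0)L-iE_j\bigr)\leq b\,|\Sigma'|\,t^n
$$
conditions on the sections of $t\pi^*L$, with $b$ independent of $\Sigma$. On the other hand $h^0(t\pi^*L)\sim|\Sigma|L^nt^n/n!$.
\end{proof}

Divisors on the covers $Y_\Sigma$ will be $\Q$-Cartier and defined over $k$, and we identify them with their pullbacks to higher models. Every modification of $Y_\Sigma$ is dominated by some $Y'_\Sigma$. So a non-zero ideal sheaf defines a divisor, and we write $D_Z$ for the divisor defined by the ideal of a proper closed set $Z$.

On a high model any divisor is a combination of the $E_\beta$. After a further toroidal modification, the difference of two divisors takes the form $D_1-D_2=P-Q$, with $P,Q$ effective and disjoint. We put
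$$
\min(D_1,D_2)=D_1-P=D_2-Q.
$$
If $L-D_1$ and $L-D_2$ are nef then so is $L-\min(D_1,D_2)$, since no curve lies in both $P$ and $Q$.

Finally, all currents will have bidimension $(1,1)$. We use the theorem of Skoda and El Mir \cite[III.2]{Dem} in two forms. A closed positive current of finite mass on the complement of an analytic set has closed trivial extension. The restrictions of a closed positive current to an analytic set and to its complement are closed.

If $R$ is closed and positive on a projective variety, then $R\cdot D\geq0$ when $D$ is nef. The same holds when $D$ is effective and carries no mass of $R$. Indeed, write $dd^cg=[D]-\tau$, and let $\chi$ be convex, constant near $-\infty$ and equal to the identity near $+\infty$. The smooth forms
$$
\tau+dd^c\chi(g+t)\geq(1-\chi'(g+t))\,\tau
$$
represent $D$, and the right side tends boundedly to zero off $D$ as $t\to\infty$.

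\section{Compact Divisors}

In this section we fix a prime $\ell$ and an infinite $\Gamma$-orbit $\Orb$ of subspaces. Put
$$
q_n(W)=W(\ell^n),\qquad\Sigma_n=q_n(\Orb),\qquad Y_n=Y_{\Sigma_n}.
$$
The maps $q_n$ eventually separate any two members of $\Orb$. Thus the $Y_n$ form a tower of irreducible covers of unbounded degree.

\begin{definition}
A \emph{compact divisor} is a finite formal sum
$$
F=\sum a_{j,o}E_{j,o},\qquad a_{j,o}\in\Q_{\geq0},
$$
on some model, in which each $o\subset\Orb$ is a \emph{finite} $\Pi_j$-orbit. For large $n$ it defines the divisor $F_n=\sum a_{j,o}E_{q_n(o)}$ on $Y_n$.
\end{definition}

Compact divisors pull back to compact divisors on higher models, compatibly with $F\mapsto F_n$ for large $n$.

\begin{lemma}\label{stable}
For each ample divisor $L$ on $Y$ there is an integer $m_0$ with the following property. Let $m$ be a multiple of $m_0$, and $A$ a compact divisor on $Y$ with integer coefficients. Let $B_n\subset Y_n$ be the common zero locus of the sections of $m\pi^*L$ which vanish along $A_n$. Then, for large $n$, we have $B_n\neq Y_n$, and $B_{n+1}$ maps homeomorphically onto $B_n$.
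\end{lemma}

\begin{proof}
We may assume that $L$ is very ample. The pair formed by $Y_n$ and its reduced boundary is log canonical, with log canonical divisor $\pi^*(K_Y+E)$. It becomes klt when the boundary is slightly decreased. By Kawamata--Viehweg vanishing, $\pi_*\OO\otimes\OO(tL)$ has no higher cohomology once $tL-K_Y-E$ is ample. By Castelnuovo--Mumford regularity, $\pi_*\OO\otimes\OO(m_0L)$ is then globally generated for some $m_0$ independent of $n$. Consequently $m\pi^*L$ is free and separates the points of every $Y_n$.

Let $Q_n$ be the image of $H^0(Y_n,m\pi^*L)$ under restriction to $A_n$. A neighborhood of each component of $A_n$ is independent of $n$ for large $n$. So $\dim Q_n$ is bounded, and pullback gives injections $Q_n\to Q_{n+1}$. Hence $Q_n=Q$ is eventually constant.

Evaluation defines injective morphisms $B_n\to\PP(Q^\vee)$ which commute with the maps $B_{n+1}\to B_n$. Their images form a descending chain of Zariski closed sets, which stabilizes. The maps $B_{n+1}\to B_n$ are then continuous bijections of compact spaces. Since the degrees of the covers are unbounded, $B_n\neq Y_n$.
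\end{proof}

The set $B_n$ may contain points at which the ramification of the tower is unbounded. A second model is needed to separate these from $A$.

\begin{theorem}\label{cheap}
Let $A$ be a compact divisor on $Y$, let $L$ be ample and let $\epsilon>0$ be rational. There is a higher model $Y'$ such that, for every ample $\Q$-divisor $L'$ on $Y'$, there is a compact divisor $F\geq A$ for which
$$
\pi^*(\epsilon L+L')-F_n
$$
is nef for all large $n$.
\end{theorem}

\begin{proof}
Take $m=m_0$ as in Lemma \eqref{stable}. Choose an integer $M\geq m/\epsilon$ with $MA$ integral, and apply the lemma to $MA$. We identify the resulting sets $B_n$, for large $n$, with a single space $B$.

For $b=(b_n)\in B$ over $y\in Y$, let $\Lambda_n(b)\subset\Pi_y=\Z^I$ be the common stabilizer of the elements of the orbit which corresponds to $b_n$. Put
$$
\Lambda(b)=\bigcap_n\Lambda_n(b).
$$
Each $\Lambda_n$ is locally constant on the part of $B$ where $I$ is fixed, and this part has finitely many connected components. So only finitely many pairs $(I,\Lambda(b))$ occur. Let $Y'\to Y$ be a smooth projective toroidal modification for which each of the cones $\Lambda(b)_\R\cap\R_{\geq0}^I$ is a union of cones of the subdivision.

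Now apply Lemma \eqref{stable} on $Y'$ to the sections of $t\pi^*(mL+ML')$ which vanish along $tMA_n$, with $t$ sufficiently divisible. We obtain sets $B'_n$, a space $B'$ and lattices $\Lambda(b')$. Since $tML'$ is free, $B'$ maps into $B$.

Call a point $b'\in B'$ over $y'$ \emph{good} if there is a finite $\Pi_{y'}$-orbit $o(b')\subset\Orb$ such that $q_n(o(b'))$ corresponds to $b'_n$ for all large $n$. This orbit is then unique. The points of $A$ are good. We claim that the set $B^0$ of good points is open and closed in $B'$.

Let $P$ be a small polydisk centered at $y'$, and $P_n$ the component of its preimage which contains $b'_n$. A connected neighborhood of $b'$ in $B'$ which lies over $P$ maps into every $P_n$. If $b'$ is good, then each point $b''$ of this neighborhood is good, with $o(b'')\subset o(b')$. Thus $B^0$ is open.

Suppose that $b'$ lies in the closure of $B^0$, and write $\Pi_{y'}=\Z^{I'}$. The points at which $\Lambda$ has finite index form a constructible set containing $B^0$. So there is an analytic arc in $B'$ centered at $b'$ whose other points belong to this set. Let $J\subset I'$ index the boundary coordinates which vanish identically on the arc. Let $a\in\Z_{>0}^{I'-J}$ record the orders of vanishing of the others.

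There is an integer $e>0$ with $e\Z^J\subset\Lambda_n(b')$ for all $n$. The punctured arc lifts to every $P_n$, so $a\in\Lambda_n(b')+\Z^J$. Therefore
$$
e\,(a,1,\dots,1)\in\Lambda(b').
$$
This is an interior point of the cone of $y'$. Moreover $\Lambda(b')$ is the preimage of $\Lambda(b)$, where $b\in B$ is the image of $b'$. By the choice of $Y'$ the whole cone lies in $\Lambda(b)_\R$, and so $\Lambda(b')$ has finite index. A nearby good point supplies $W\in\Orb$ such that $q_n(W)$ lies in the orbit of $b'_n$ for all $n$. The stabilizer of $W$ in $\Z^{I'}$ is $\Lambda(b')$. Hence $b'$ is good, which proves the claim.

By compactness there is a large $n_1$ such that $q_{n_1}$ is injective on every $o(b')$. For $n\geq n_1$, the map $Y'_n\to Y'_{n_1}$ is then a local isomorphism along $B^0_n$. So $B^0_n$ is open and closed in the preimage of $B'_{n_1}$.

Let $F^0$ be the divisor defined by the part of the base ideal at level $n_1$ which is supported on $B^0_{n_1}$. Write it on a higher model as a combination of divisors $E_\beta$. Along $E_\beta$, each element of $\beta$ has a unique lift to the orbit $o(b')$ of the underlying point of $B^0$. These lifts are locally constant, by the proof of openness. They form a finite orbit in $\Orb$ which maps bijectively onto $\beta$. Thus $F^0$ is a compact divisor, and $F^0\geq tMA$.

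At level $n\geq n_1$, the pullback of the base ideal defines a divisor $F^0_n+F^1_n$ whose two terms are effective and disjoint. The divisor
$$
t\pi^*(mL+ML')-F^0_n-F^1_n
$$
is free. So $t\pi^*(mL+ML')-F_n^0$ has non-negative degree on curves not contained in $F^1_n$. The same is true for curves in $F^1_n$, since these miss $F^0_n$. Take $F=F^0/(tM)$.
\end{proof}

\section{Sparsity of Cusps}

This section makes no use of Hodge theory. Fix a non-principal ultrafilter on the positive integers. Limits in $i$, and the phrase ``almost all $i$'', refer to it.

\begin{definition}
A \emph{torsion sequence} consists of curves $c_i:C_i\to S$, integers $N_i\to\infty$, and flat sections $v_i$ of $c_i^*\V/N_i$. We require the $N_i$ to be all prime or all powers of one prime $\ell$.

Choose paths from the curves to the base point. The $v_i$ then have a limit $v\in V_K$, where $K$ is the ultraproduct of the fields $\Z/N_i$ in the first case and $K=\Q_\ell$ in the second. The sequence is
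\begin{itemize}
\item \emph{generic} if, for each proper closed $Z\subset S$, we have $c_i(C_i)\not\subset Z$ for almost all $i$;
\item \emph{non-degenerate} if $v\neq0$ and the $\Gamma$-hull of $v$ is $V$.
\end{itemize}
\end{definition}

\begin{theorem}\label{sparse}
Let $X$ be a model with $X-E=S$. Consider a generic, non-degenerate torsion sequence whose curves have degrees $d_i>0$ with respect to an ample divisor on $X$. Then
$$
\lim s(C_i)/d_i=0.
$$
\end{theorem}

We begin with two observations. First, the pullback of an ample divisor to a higher model is big. By genericity, the degree of $C_i$ on any fixed model is therefore $O(d_i)$.

Second, fix an integer $e$. The points at which $\bar C_i$ meets $E$ with total multiplicity greater than $e$ number $O(d_i/e)$, with a constant independent of $e$. Take a toroidal modification of $X$ having a ray through every lattice point with coordinate sum at most $e$. On this model, each remaining cusp lies on just one boundary component, with multiplicity at most $e$. It thus suffices to prove the following.
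\begin{itemize}
\item[$(*)$] Let $E_j$ be a boundary component of a model, and suppose $\gamma_j^a\neq1$. Then $\bar C_i$ has $o(d_i)$ points at which it meets $E_j$ with multiplicity $a$ and meets no other component.
\end{itemize}
At such a point $v_i$ is fixed by $\gamma_j^a$.

Suppose that the $N_i$ are powers of $\ell$. Let $\Sigma$ be the $\Gamma$-orbit of $v$ modulo $\ell^n$, and $\Sigma'$ the subset fixed by $\gamma_j^a$. By Lemma \eqref{haar} with $H=\ker(\gamma_j^a-1)$, we have $|\Sigma'|/|\Sigma|\to0$ as $n\to\infty$. Put $A=\sum_{\beta\subset\Sigma'}E_\beta$. Given $M$, Lemma \eqref{big} shows that a multiple of $\pi^*L-MA$ is effective for some $n$. Almost all $C_i$ lift to $Y_\Sigma$ and are not contained in this effective divisor. The points in $(*)$ lie on $A$, so there are at most $\bar C_i\cdot L/M$ of them. This proves $(*)$.

For the rest of the section the $N_i=p_i$ are primes, and $\ell$ is any fixed prime.

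\begin{construction}
Let $\mathcal P$ be the set of all families of subspaces of $V$. It is compact and metrizable in the product topology. For a finite $\Gamma$-set $\Sigma$, let $\K_{Y,\Sigma}\to\hat Y$ be the flat bundle with fiber $\mathcal P\times\Sigma$. It maps to $Y_\Sigma$. The $\Sigma$-cover of $c_i^{-1}(Y-E)$ maps to $\K_{Y,\Sigma}$ by means of the flat family
$$
\{\,W\mid v_i\in W(p_i)\,\}.
$$
For a smooth $(1,1)$-form $\alpha$ on $Y_\Sigma$, the images of the measures $d_i^{-1}c_i^*\alpha$ have bounded total variation. Their limits on $Y$ and on all higher models are compatible, and define a measure on
$$
\K_\Sigma=\varprojlim_Y\K_{Y,\Sigma}.
$$
We write $\int\phi\,\alpha$ for the integral of a bounded Borel function $\phi$. If $\phi\geq0$, then $T_\phi:\alpha\mapsto\int\phi\,\alpha$ is a positive current on each $Y_\Sigma$.

When $\Sigma$ is a point we write $\K$ for $\K_\Sigma$, and $T$ for the current of the constant function $1$. The map $\K_\Sigma\to\K$ is a finite covering, and the measure of a pulled back form is the pulled back measure.
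\end{construction}

Let $\phi\geq0$ be locally constant on the part of $\K_{Y,\Sigma}$ over an open set $U\subset Y$. Then $\phi$ is constant on each component of the curves over $U$, so $T_\phi$ is closed there. Taking $U=U_j$ and $\Sigma$ a point, Stokes' theorem gives
\begin{equation}\label{count}
\int\phi\,\tau_j=\lim\frac1{d_i}\sum_{z\in\bar C_i}\phi(z)\,(\bar C_i\cdot E_j)_z\;\geq0.
\end{equation}

For fixed $W,W'$ and large $p$ we have $W(p)\cap W'(p)=(W\cap W')(p)$. So, outside a set which is null for all our measures, the family attached to a point $x\in\K$ consists of all subspaces containing a single subspace
$$
W_0=W_0(x)\neq0.
$$
By non-degeneracy, the $\Gamma$-hull of $W_0$ is almost surely $V$. We discard the exceptional points. If $y$ is the image of $x$ on a model, and $G$ is either $y$ or a stratum through $y$, we let $W_G(x)$ be the $\Pi_G$-hull of $W_0(x)$.

To describe the closed pieces of $T$, fix $Y$ and an open set $U\subset Y$. Let $Z$ be the smallest $k$-subvariety containing $y$. Let $Z^\circ$ be the set of smooth points of $Z$ which lie only on those $E_j$ that contain $Z$. A point $(x,\sigma)\in\K_\Sigma$ over $U$ determines $Z$, together with a point $(\hat y,W_y,\sigma)$ of a covering space of the preimage of $Z^\circ\cap U$ in $\hat Y$.

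Two points belong to the same \emph{cell} if they give the same $Z$ and the same connected component of this covering space. There are countably many cells, and those of a higher model refine those of $Y$. A function is \emph{cellular} over $U$ if it is measurable for the $\sigma$-algebra generated by the cells of all higher models.

\begin{lemma}\label{closed}
If $\phi\geq0$ is bounded and cellular over $U$, then $T_\phi$ is closed over $U$.
\end{lemma}

\begin{proof}
Closedness is preserved by proper push-forward and by bounded monotone limits. By the monotone class theorem, it suffices to treat one cell on its own model.

Let $P$ be a small polydisk centered at $y\in Z^\circ$, and let $o$ be a finite $\Pi_y$-orbit of pairs $(W,\sigma)$. Let $B(o)$ be the set of points $(x,\sigma)$ over $P$ such that $(W,\sigma)\in o$ for some $W$ in the family of $x$. It is open and closed. Remove from it the sets $B(o')$, for all finite orbits $o'$ whose subspaces have smaller dimension. The result is a decreasing intersection of open and closed sets, so its current is closed. Over $Z^\circ\cap P$ it is the set where $(W_y,\sigma)\in o$.

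Now restrict this current to $Z$, remove the countably many proper $k$-subvarieties of $Z$, and sum over the orbits $o$ which belong to the cell. This shows that the current of the cell is closed away from $Z-Z^\circ$. It has no mass there, so it is closed.
\end{proof}

\begin{construction}
The $k$-local rings of the images of $x$ on all models have as union a valuation ring of $k(S)$. Let $\nu=\nu_x$ be the valuation, with its value group tensored with $\Q$. It assigns a value to each divisor, and likewise to divisors on $Y_\Sigma$ once a point of $\K_\Sigma$ over $x$ is given. We put $\nu(Z)=\nu(D_Z)$ and $\nu(Y)=\infty$.

For $0\leq m<r$, let $\Delta_m$ be the convex subgroup generated by the values $\nu(G)$, where $G$ runs over the strata through $x$, on all models, with $\dim W_G\leq m$. Thus $\Delta_0=0$. The \emph{$m$-center} of $x$ on a model is the center of the valuation $\nu$ modulo $\Delta_m$. It is the smallest $k$-subvariety $Z$ with $\nu(Z)\notin\Delta_m$. Put
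$$
W_{m+1}=\bigcap_{\nu(G)\notin\Delta_m}W_G,
$$
the intersection being over strata on all models.

Any two of these strata receive a map from the smallest stratum containing the $m$-center on a common higher model. The intersection is therefore attained. Moreover,
\begin{equation}\label{high}
W_{m+1}=W_G
\end{equation}
whenever the $m$-center on a sufficiently high model is a stratum $G$. We obtain a chain
$$
W_0\subset W_1\subset\cdots\subset W_r=V,\qquad\dim W_m\geq m.
$$
If $1\leq m<r$ and $\dim W_m>m$, then $\Delta_m=\Delta_{m-1}$, and so $W_{m+1}=W_m$.
\end{construction}

Each subspace $W_G$ is determined by $W_y$, and is flat along cells. An inequality between the values of two divisors says that the image of $x$ on some model does, or does not, lie in a $k$-subvariety. Hence the conditions $\nu(Z)\in\Delta_m$ and $W_{m+1}=W_G$ define cellular sets, being countable Boolean combinations of such conditions. This shows that the sets and functions to which we apply Lemma \eqref{closed} below are cellular.

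We can now lift pieces of $T$ to the towers of \S3. Let $1\leq m<r$, and let $\Orb$ be a $\Gamma$-orbit of $m$-dimensional subspaces. Let $T_n$ be the closed current of the set
$$
\{\,(x,q_n(W_m))\mid W_m(x)\in\Orb\,\}\subset\K_{\Sigma_n}.
$$
It vanishes unless $\Orb$ is infinite, and $\pi_*T_n\leq T$. For an irreducible $k$-subvariety $G$ of a model $Y$, let $T^G_n$ be the part of $T_n$ on which the $m$-center is $G$.

\begin{lemma}\label{positive}
Suppose that, on every model and for every finite $\Pi_j$-orbit $o\subset\Orb$,
\begin{equation}\label{flux}
\int\one_{\{W_m\in o\}}\,\tau_j\geq0.
\end{equation}
Then $T^G_{n_0}\cdot D\geq0$ for every effective divisor $D$ at level $n_0$ whose image in $Y$ does not contain $G$.
\end{lemma}

\begin{proof}
By \eqref{flux} and dominated convergence, every compact divisor $F$ satisfies
\begin{equation}\label{compactpos}
\lim_{n\to\infty}T_n\cdot F_n\geq0.
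\end{equation}
For each $x$ with $W_m\in\Orb$, the value of $F_n$ at $(x,q_n(W_m))$ is eventually constant. We denote it by $\nu(F)$.

These values lie in $\Delta_m$. Indeed, if $x$ lies over $E_j$ and $W_m$ is $\Pi_j$-finite, then $W_{E_j}\subset W_m$. They are also cofinal in $\Delta_m\neq0$. To see this, note that $\Delta_m$ is generated by the values of the strata $G'$ with $\dim W_{G'}\leq m$ and $\nu(G')\notin\Delta_{m-1}$. For these $W_{G'}=W_m$. So the exceptional divisor of the blow-up of $G'$ gives a compact divisor of value $\nu(G')$.

There are only countably many compact divisors. By Theorem \eqref{cheap}, we can choose for each integer $h\geq1$ a compact divisor $F^h$ and a nef divisor $L^h$ on a model such that:
\begin{itemize}
\item every compact divisor is at most $F^h$ for large $h$;
\item $T\cdot L^h\leq1/h$, and $\pi^*L^h-F^h_n$ is nef for large $n$.
\end{itemize}
At level $n$, put
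$$
D_1=D+F^h_n,\qquad D_2=\min(2F^h_n,\,D_G/h),
$$
with $D_2=2F^h_n$ if $G=Y$. Choose an ample $L$ on $Y$, with $L-D_G$ nef if $G\neq Y$. Then $\pi^*(2L^h+L/h)-D_2$ is nef.

Write $D_1-D_2=P-Q$ as in \S2. One model serves for all large $n$, since only finitely many coefficients occur. Split $T_n=R+R'$, where $R$ is the restriction to the support of $Q$. Then $R\cdot P=0$ and $R'\cdot Q\geq0$. Using $\pi_*T_n\leq T$, we find
$$
T_n\cdot\min(D_1,D_2)=R\cdot(D_1-P)+R'\cdot(D_2-Q)\leq R\cdot D+O(1/h),
$$
uniformly in $n$. The divisor $\min(D_1,D_2)$ is effective and at most $2F^h_n$, with coefficients independent of $n$. It therefore comes from a compact divisor.

Let $\theta$ be a fixed smooth form representing $D$ at level $n_0$. Letting $n\to\infty$ and using \eqref{compactpos}, we see that the integral of $\theta$ over the lift of the set
$$
\{\,W_m\in\Orb,\quad\nu(D)<\nu(F^h),\quad\nu(D)+\nu(F^h)<\nu(G)/h\,\}
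$$
is at least $-O(1/h)$. As $h\to\infty$, these sets converge pointwise to
$$
\{\,W_m\in\Orb,\quad\nu(D)\in\Delta_m,\quad\nu(G)\notin\Delta_m\,\}.
$$
The integral of $\theta$ over this set is therefore non-negative.

Finally, let $Z\subsetneq G$ be a closed $k$-subset containing the intersection of $G$ with the image of $D$. Apply the preceding inequality to $D+\epsilon D_Z$, and let $\epsilon\to0$. The integral of $\theta$ is then non-negative over the points whose $m$-center lies in $G$ but not in $Z$. Letting $Z$ increase through a cofinal sequence proves the lemma.
\end{proof}

\begin{lemma}\label{induction}
Let $E_j$ be a boundary component of a model $Y$, and $\HH$ a finite $\Pi_j$-stable set of proper subspaces. Over $U_j$, define
$$
a_m(x)=\#\{\,H\in\HH\mid H\supset W_m(x),\ H\not\supset W_{m+1}(x)\,\}.
$$
Then $\int a_m\,\tau_j\leq0$ for $0\leq m<r$.
\end{lemma}

\begin{proof}
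We use induction on $m$, for all $Y$, $j$ and $\HH$ at once. The function
\begin{equation}\label{sum}
\sum_m a_m=\#\{\,H\in\HH\mid H\supset W_0\,\}
\end{equation}
is locally constant, so its integral against $\tau_j$ is non-negative by \eqref{count}. Let $m\geq1$, and take for $\HH$ a finite orbit $o$ of $m$-dimensional subspaces. Then $a_m=\one_{\{W_m\in o\}}$ and the later terms vanish. The inductive hypothesis therefore gives \eqref{flux}, and Lemma \eqref{positive} is available.

\smallskip
\emph{Reduction to a stratum.} Take a high model, and partition $\K$ according to the $m$-center $G$ on it. For each $G$, pass to a further model on which $G$ becomes a stratum. On the corresponding part of $\K$ put
$$
a^G=\#\{\,H\in\HH\mid H\supset W_m,\ H\not\supset W_G\,\}.
$$
Put $a^G=0$ elsewhere, and also where $m\geq1$ and $\dim W_m>m$. By \eqref{high}, $\sum_Ga^G$ converges pointwise and boundedly to $a_m$ as the high model runs through a cofinal sequence. It suffices to prove that $\int a^G\tau_j\leq0$.

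By Lemma \eqref{closed}, the current of $a^G$ is closed over $U_j$. We may therefore replace $E_j$ by the components of its pullback, and assume that $G$ is a stratum of $Y$. If $G\subset E_j$, then every $H\in\HH$ is $\Pi_G$-finite, and $a^G=0$. So we may assume that $G\cap E_j$ is a union of boundary components of $G$.

If $m\geq1$, put $W(x)=W_m(x)$. If $m=0$, put $W(x)=W_y(x)$, where $y$ is the image of $x$ in $Y$. In both cases $W(x)$ has $\Pi_G$-hull $W_G(x)$, and it lies in the same members of $\HH$ as $W_m$.

Fix a $\Gamma$-orbit $\Orb$. Let $T^G_n$ be the closed current obtained by lifting, by means of $q_n(W(x))$, the points with $m$-center $G$ and $W(x)\in\Orb$. The conclusion of Lemma \eqref{positive} holds for $m=0$ as well. In that case $y$ is a $k$-generic point of $G$, so the divisor $D$ carries no mass.

\smallskip
\emph{A divisor of small degree.} Let $\Xi$ be the $\bar\Pi_G$-orbit of $W\otimes\Q_\ell$, for some $W\in\Orb$. Countably many such orbits partition $\Orb$, so it suffices to bound the integral over $\{W(x)\in\Xi\}$.

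The image $\beta_n\subset\Sigma_n$ of $\Xi$ corresponds to a component $G_n$ of the preimage of $G$ in $Y_n$. The $\Pi_G$-hull is an equivariant function on $\Xi$ with finitely many values. So for large $n$ it factors through a function $\sigma\mapsto\bar\sigma$ on $\beta_n$. Over $G\cap U_j$, put
$$
b_n(\sigma)=\#\{\,H\in\HH\mid H(\ell^n)\supset\sigma,\ H\not\supset\bar\sigma\,\},
$$
and extend $b_n$ by zero to $\Sigma_n$.

Let $A_n$ be the divisor on $G_n$ obtained from the pullback of $E_j$ by giving each of its components the weight $b_n$. It extends to a neighborhood of $G_n$, and is represented there by $b_n\tau_j$. By dominated convergence,
\begin{equation}\label{limit}
\lim_{n\to\infty}T^G_n\cdot A_n=\int a^G\,\one_{\{W(x)\in\Xi\cap\Orb\}}\,\tau_j.
\end{equation}

By Lemma \eqref{haar}, the proportion of $\beta_n$ on which $b_n\neq0$ tends to zero along each component of $G\cap E_j$. Apply Lemma \eqref{big} to $G_n\to G$ and to each of these components. For any $M$ and all large $n$, a multiple of $\pi^*L-MA_n$ is then linearly equivalent to an effective Cartier divisor $D'$ on $G_n$. Here $L$ is a fixed ample divisor on $Y$.

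Let $D$ be the divisor defined by the ideal of $D'$ in $Y_n$. On the blow-up of this ideal, the strict transform of $G_n$ is isomorphic to $G_n$, and $D$ restricts on it to $D'$. This strict transform supports the part of $T^G_n$ which lies over $G_n$, because it is the center of the valuation modulo $\Delta_m$. The inequality $T^G_n\cdot D\geq0$ therefore gives
$$
M\,T^G_n\cdot A_n\leq T\cdot L.
$$
Since $M$ is arbitrary, \eqref{limit} is at most zero.
\end{proof}

To finish the proof of Theorem \eqref{sparse}, take $\HH=\{H\}$ with $H=\ker(\gamma_j^a-1)$. For large $p_i$, each point counted in $(*)$ satisfies $v_i\in H(p_i)$. By Lemma \eqref{induction}, the integral of \eqref{sum} against $\tau_j$ is at most zero. Equation \eqref{count} now gives $(*)$.

\section{The Torsion Theorem}

We now return to variations of Hodge structure. The gonality of a curve $C$ is the least degree of a non-constant map $\bar C\to\PP^1$.

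\begin{theorem}[Torsion Theorem]\label{main}
Let $\V$ be a polarizable variation of integral Hodge structure on a smooth quasi-projective complex variety $S$. For every $d$, the orders of the groups
$$
H^1(C,c^*\V)_{\tors}
$$
are bounded as $c:C\to S$ runs over all curves of gonality at most $d$.
\end{theorem}

The following lemma supplies the non-degeneracy required in \S4.

\begin{lemma}\label{hull}
Consider a generic torsion sequence with limit $v\neq0$, and let $W$ be the $\Gamma$-hull of $v$. Then almost all $c_i$ lift to the finite cover of $S$ defined by the stabilizer of $W$. After replacing the $N_i$ by divisors which still tend to infinity, the $v_i$ form a generic, non-degenerate torsion sequence for the local system $W\cap V_\Z$ on this cover.
\end{lemma}

\begin{proof}
Suppose that $g_i\in\Gamma_{C_i}$ moves $W$ for almost all $i$. Then $g_iW$ equals one fixed subspace $W'\neq W$ for almost all $i$. Since $g_i$ fixes $v_i$, we get $v\in(W\cap W')_K$. This contradicts the minimality of $W$, so the curves lift.

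In the prime case, $v_i\in W(N_i)$ for almost all $i$. In the $\ell$-adic case, replace $N_i$ by the largest divisor modulo which this holds. Non-degeneracy follows from the minimality of $W$.
\end{proof}

\begin{proof}[Proof of Theorem \eqref{main}]
\emph{Step 1: rational curves.} Let $S_d$ be the variety of unordered $d$-tuples of distinct points of $S\times\mathbb A^1$. It carries the variation $\V_d$ whose fiber is the sum of the fibers of $\V$ at the $d$ points. Let $f:\bar C\to\PP^1$ have degree $d$. Together with $c$, a primitive element for the extension of function fields defines a map from an open subset of $\PP^1$ to $S_d$. This map pulls $\V_d$ back to $f_*c^*\V$. After removing finitely many points, $f_*c^*\V$ and $c^*\V$ have the same cohomology. It thus suffices to treat curves with $\bar C=\PP^1$.

\smallskip
\emph{Step 2: a torsion sequence.} Suppose that the torsion is unbounded on such curves. By \eqref{tors}, there is a torsion sequence in which the connecting homomorphism sends $v_i$ to a class of exact order $N_i$ in $H^1(C_i,\V)$. This property persists when $N_i$ is replaced by a divisor.

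Replace $S$ by the smooth locus of the smallest closed set containing almost all the curves, and shrink the curves accordingly. The sequence becomes generic. By Lemma \eqref{hull} we may also assume it to be non-degenerate. The price is that $\V$ is now only a sublocal system of a variation. Let $\U$ be the sum of the isotypic components of that variation which meet $\V$. It is a variation containing $\V$, with the same monodromy group $\Gamma$.

\smallskip
\emph{Step 3: descent.} Choose a dominant rational map $S\dashrightarrow B$ whose general fiber is connected and has finite monodromy, with $\dim B$ minimal. After shrinking, it is a topological fiber bundle of smooth varieties \cite{Ve}. The monodromy of a fiber is a finite normal subgroup $\Phi\subset\Gamma$, and the Hodge filtration of $\U$ is flat along the fibers. Hence
$$
\U'=\bigoplus_{t=1}^{|\Phi|}(\U^{\otimes t})^\Phi\quad\supset\quad\V'=\bigoplus_{t=1}^{|\Phi|}(\V^{\otimes t})^\Phi
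$$
descend to a variation and a sublocal system on $B$.

The polynomial map
$$
w\mapsto w'=\Bigl(\,\sum_{f\in\Phi}(fw)^{\otimes t}\Bigr)_t
$$
is $\Gamma$-equivariant. By Newton's identities, it separates $\Phi$-orbits over any field of characteristic zero. So the $v'_i$ form a generic torsion sequence on $B$, with limit $v'\neq0$. Apply Lemma \eqref{hull} to it. We obtain a subspace $W'\subset V'$, its stabilizer $\Gamma'\subset\Gamma$, and a finite cover $B'\to B$.

We claim that an element $\gamma\in\Gamma'$ which acts trivially on $W'$ lies in $\Phi$. For each $g\in\Gamma'$ we have $\gamma gv'=gv'$, and hence $\gamma gv\in\Phi gv$. Thus $v$ lies in
$$
\bigcap_{g\in\Gamma'}g^{-1}\Bigl(\,\bigcup_{f\in\Phi}\ker(\gamma-f)\Bigr)_K.
$$
By noetherianity, this is a finite union of rational subspaces. Its maximal members are permuted by $\Gamma'$, so they are $\Gamma$-finite. By non-degeneracy one of them is $V$. Therefore $\gamma=f$ for some $f\in\Phi$, as claimed.

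It follows that $\U'$ has monodromy group $\Gamma/\Phi$, and that a curve in $B'$ has the same cusps for $\U'$ as for $W'$. Moreover, the period map of $\U'$ is generically immersive. Otherwise its Stein factorization, which is algebraic by \cite{BBT} and has finite monodromy on its general fiber, would contradict the minimality of $B$.

\smallskip
\emph{Step 4: bounded degree.} Let $d_i$ be the degree of $C_i$ in a fixed compactification of $B'$. Lemma \eqref{arakelov} gives $d_i\leq b\,s(C_i)$ for almost all $i$. If $d_i\to\infty$, this contradicts Theorem \eqref{sparse}. So the $d_i$ are bounded for almost all $i$.

The images of curves of bounded degree belong to finitely many topologically trivial families \cite{Ve}, and each non-constant $C_i$ has bounded degree over its image. Hence the images of the $\Gamma_{C_i}$ in $\Gamma/\Phi$ fall into finitely many conjugacy classes. The group $\Gamma_{C_i}$ has index at most $|\Phi|$ in the finitely generated group $\Gamma_{C_i}\Phi$. So the $\Gamma_{C_i}$ themselves fall into finitely many conjugacy classes. By \eqref{tors}, the groups $H^1(C_i,\V)_{\tors}$ have bounded order. This contradicts $N_i\to\infty$.
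\end{proof}

For a smooth projective family over $S$, the theorem bounds the number of torsion sections of each intermediate Jacobian, over all curves of gonality at most $d$ on which the corresponding local system has no invariants. It also controls congruences.

\begin{corollary}\label{cong}
Let $\V_1$ and $\V_2$ be variations of rank $r$ on $S$. For each $d$ there is $N_0$ with the following property. If $C\to S$ has gonality at most $d$, and $\V_1/N\cong\V_2/N$ on $C$ for some $N>N_0$, then the local systems $\V_1\otimes\Q$ and $\V_2\otimes\Q$ are isomorphic on $C$.
\end{corollary}

\begin{proof}
Let $t>0$ annihilate $H^1(C,Hom(\V_1,\V_2))_{\tors}$ for all such curves. If $f$ is an isomorphism modulo $N$, then $tf$ lifts to a flat integral homomorphism. Its determinant is congruent to $t^r$ times a unit, and so is non-zero once $N>t^r$.
\end{proof}

\begin{corollary}[Geometric Frey--Mazur]
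For all $n$ and $d$ there is $N_0$ with the following property. Let $A_1$ and $A_2$ be abelian varieties of dimension $n$ over the function field of a complex curve of gonality at most $d$. Suppose that $A_1[N]\cong A_2[N]$ as Galois modules for some $N>N_0$. Then their rational monodromy representations are isomorphic. If these are absolutely irreducible, then $A_1$ and $A_2$ are isogenous.
\end{corollary}

\begin{proof}
By Zarhin's trick \cite{Za}, $(A_i\times A_i^\vee)^4$ is principally polarized over the function field. It is therefore pulled back from the universal family over the quasi-projective scheme of linearly rigidified principally polarized abelian varieties \cite[Chapter 7]{MFK}.

Apply Theorem \eqref{main} to the $Hom$ local system on the smooth strata of the square of this scheme. Over the curve, $Hom(H_1(A_1),H_1(A_2))$ is a direct summand of that local system. So the proof of Corollary \eqref{cong} gives the first assertion. In the absolutely irreducible case, the flat homomorphisms form a Hodge structure of rank one and weight zero. They are then morphisms of variations, and hence come from isogenies \cite[4.4.3]{De}.
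\end{proof}

\begin{remark}
For $n=1$ this recovers the main theorem of \cite{BT1}. The same parameter scheme, with $H_1$ in place of $Hom$, recovers the uniform boundedness of torsion on abelian varieties without fixed part \cite{LY}.
\end{remark}

Two examples show that the hypothesis on $\V$ in Theorem \eqref{main} is needed. Let $S=\C^*$, let $\gamma$ be the monodromy, and let $c_n(z)=z^n$. Then
$$
H^1(\C^*,c_n^*\V)=\operatorname{coker}(\gamma^n-1).
$$
For $\gamma=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, the local system underlies an admissible variation of mixed Hodge structure, and the torsion is $\Z/n$. For $\gamma=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, it is semisimple, and the torsion grows exponentially. In both cases $c_n$ has degree $n$ and two cusps. This agrees with Theorem \eqref{sparse}, while the conclusion of Lemma \eqref{arakelov} fails.

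\begin{thebibliography}{99}

\bibitem{ABB} M. Ab\'ert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault and I. Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math. 185 (2017).

\bibitem{Ab} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996).

\bibitem{BBT} B. Bakker, Y. Brunebarbe and J. Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. 232 (2023).

\bibitem{BT1} B. Bakker and J. Tsimerman, \emph{$p$-torsion monodromy representations of elliptic curves over geometric function fields}, Ann. of Math. 184 (2016).

\bibitem{BT2} B. Bakker and J. Tsimerman, \emph{The geometric torsion conjecture for abelian varieties with real multiplication}, J. Differential Geom. 109 (2018).

\bibitem{Br} Y. Brunebarbe, \emph{Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures}, preprint (2020).

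\bibitem{CT1} A. Cadoret and A. Tamagawa, \emph{On a weak variant of the geometric torsion conjecture}, J. Algebra 346 (2011).

\bibitem{CT2} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, I, II}, Duke Math. J. 161 (2012) and 162 (2013).

\bibitem{CKS} E. Cattani, A. Kaplan and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).

\bibitem{De} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{Dem} J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}, online book.

\bibitem{EHK} J. Ellenberg, C. Hall and E. Kowalski, \emph{Expander graphs, gonality, and variation of Galois representations}, Duke Math. J. 161 (2012).

\bibitem{HT} J.-M. Hwang and W.-K. To, \emph{Uniform boundedness of level structures on abelian varieties over complex function fields}, Math. Ann. 335 (2006).

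\bibitem{LY} N. Looper and J. W. Yap, \emph{Uniform boundedness of torsion points on abelian varieties over function fields}, preprint (2026).

\bibitem{McQ} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998).

\bibitem{MFK} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric Invariant Theory}, third edition, Springer, 1994.

\bibitem{Na} A. Nadel, \emph{The nonexistence of certain level structures on abelian varieties over complex function fields}, Ann. of Math. 129 (1989).

\bibitem{NR} T. Napier and M. Ramachandran, \emph{The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds}, J. Amer. Math. Soc. 11 (1998).

\bibitem{No} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

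\bibitem{Ve} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

\bibitem{Za} Yu. Zarhin, \emph{A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction}, Invent. Math. 79 (1985).

\end{thebibliography}

\end{document}
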